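\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{defn}[lem]{Definition}
\newtheorem{prop}[lem]{Proposition}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Aut}{Aut}
\newcommand\Z{\mathbb{Z}}
\numberwithin{equation}{section}
\let\le\leqslant
\let\ge\geqslant
\begin{document}

\title{Reflections in locally compact envelopes of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be an irreducible non-affine Coxeter group that is bipolar; for instance, $W$ may be infinite and 2-spherical, or a virtual Poincar\'e duality group. We determine the locally compact groups that contain $W$ as a lattice. Such a group is either essentially the isometry group of a real hyperbolic space, or acts properly on the Cayley graph of a Coxeter group $W_0$ in which $W$ is a reflection subgroup of finite index. In the 2-spherical and Poincar\'e duality cases it follows that every totally disconnected group containing $W$ as a lattice is, modulo a compact open normal subgroup, an extension of $W_0$ by graph automorphisms.
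\end{abstract}

\maketitle

\section{Introduction}

The reflection group of the hyperbolic triangle with angles $\pi/3$, $\pi/3$, $\pi/4$ has index 2 in the reflection group of half that triangle. The Cayley graph of the right-angled Coxeter group defined by the incidence graph of the Fano plane has uncountably many automorphisms \cite{HP}. So a Coxeter group can be a lattice in a larger group for two reasons: further reflections may subdivide its chamber, and a Cayley graph may be flexible. Our aim is to show that, for a large class of Coxeter groups, the only other reason is real hyperbolic geometry.

Franzsen, Howlett and M\"uhlherr \cite{FHM} proved that the reflections of an infinite irreducible 2-spherical Coxeter group are determined by the abstract group. Together with \cite{CM}, this shows that its Coxeter generating sets are all conjugate. Charney and Davis \cite{CD} had reached the same conclusion for Coxeter groups acting geometrically on contractible manifolds, and Caprace and Przytycki \cite{CP} extended both theorems to the class of \textit{bipolar\/} Coxeter groups. Fioravanti \cite{Fi} has recently completed the solution of the isomorphism problem in general.

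All these results compare two Coxeter structures on one group. We ask whether the reflections of $W$ are still respected by a locally compact group $G$ containing $W$ as a lattice, for example by the automorphism group of any locally finite graph on which $W$ acts properly and cocompactly. Such a group need not normalize or commensurate $W$, and it comes with no Coxeter structure of its own.

\smallskip\noindent
{\bf Main Result:} {\it Let $(W,S)$ be an irreducible, non-affine, bipolar Coxeter system of finite rank, and let $W$ be a lattice in a second countable locally compact group $G$. Then one of the following holds.
\begin{itemize}
\item[a)] Up to finite index and a compact normal subgroup, $G$ is the isometry group of a real hyperbolic space.
\item[b)] The group $W$ is a reflection subgroup of finite index in a Coxeter group $W_0$, and its action on the Cayley graph of $W_0$ extends to a continuous proper action of $G$.
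\end{itemize}}

\smallskip
The substance of this is the totally disconnected case, which is Theorem~\ref{main}. The passage to general $G$, in Theorem~\ref{lc}, uses the work of Bader, Furman and Sauer \cite{BFS}. For the groups studied in \cite{FHM} and \cite{CD} we obtain the following rigidity theorem.

\begin{thm}\label{rigid}
Let $W$ be an infinite, irreducible, non-affine Coxeter group of finite rank that is 2-spherical or a virtual Poincar\'e duality group.
\begin{itemize}
\item[a)] If $W$ is a lattice in a totally disconnected locally compact group $G$, then $G$ has a compact open normal subgroup $K$ with $G/K\cong W_0\rtimes A$. Here $W_0$ is a Coxeter group containing $W$ as a reflection subgroup of finite index, and $A$ is a group of graph automorphisms of $W_0$.
\item[b)] Every group containing $W$ with finite index has this form modulo a finite normal subgroup.
\item[c)] If $W$ and a group $\Gamma$ act properly and cocompactly on the same connected locally finite graph, then the quotient of $\Gamma$ by a finite normal subgroup is commensurable with $W$.
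\end{itemize}
\end{thm}

In the terminology of \cite{MSSW}, Part a) says that $W$ is \textit{graphically discrete}. Part b) is a Nielsen realization theorem; for polygon groups it follows from Kerckhoff's theorem \cite{Ke}. The problem of finding all locally compact envelopes of a given group goes back to Furman \cite{Fur}. The closest earlier results that we know are those of Haglund and Paulin \cite{HP} on automorphisms of the Davis complex itself, and those of Huang and Kleiner \cite{HK} and Caprace and De Medts \cite{CDM} on right-angled Artin groups. Those last results rest on the rigidity of quasi-isometries. No such rigidity is available for the groups considered here, and we make no claim about their quasi-isometries.

The proof has three steps. We first show that each half-space of $W$, taken up to bounded distance, has an open stabilizer in $G$. The translates of the walls then form a locally finite system, but they are defined only up to bounded error, so they do not cut out any chambers. The second step constructs chambers by a compression argument, modelled on shifting in extremal set theory \cite{EKR} and on polarization in analysis \cite{BT}. The third step identifies the graph of chambers with a Cayley graph. It follows Tits' treatment of foldings \cite[Chapter 2]{Ti}; the finite case of this step is Marc's theorem on mirror graphs \cite{Ma}.

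\section{Precise statement of the main result}

All Coxeter systems have finite rank. We write $\Cay(W,S)$ for the Cayley graph, without labels, on which $W$ acts by left multiplication. The \textit{wall\/} of a reflection $r$ is the set of edges inverted by $r$. It divides $W$ into two \textit{half-spaces}, written $a$ and $-a$, and we put $r_a=r$. A system is \textit{2-spherical\/} if $ss'$ has finite order for all $s,s'\in S$.

\begin{defn}{\rm
The system $(W,S)$ is \textit{bipolar\/} if, for every wall and every $R\ge1$, the complement of the $R$-neighbourhood of the wall has exactly two components containing points arbitrarily far from it. We call $(W,S)$ \textit{admissible\/} if it is bipolar, irreducible and not affine.}
\end{defn}

Bipolarity can be read off from the Coxeter graph. An infinite irreducible system is bipolar if it is 2-spherical or if $W$ is a virtual Poincar\'e duality group. Both facts are proved in \cite{CP}.

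\begin{thm}\label{main}
Let $(W,S)$ be admissible, and let $W$ be a lattice in a totally disconnected locally compact group $G$. Then there are a Coxeter system $(W_0,S_0)$, an embedding of $W$ as a subgroup of finite index in $W_0$ taking reflections to reflections, and a continuous, proper, vertex-transitive action of $G$ on $\Cay(W_0,S_0)$ in which $W$ acts by left multiplication.

If $W'$ is a second admissible lattice in $G$, then $W_0$ can be chosen so that $W'$ too is isomorphic to a reflection subgroup of finite index in $W_0$.
\end{thm}

Conversely, $W$ is a lattice in the automorphism group of $\Cay(W_0,S_0)$ for every such $W_0$. So Theorem~\ref{main} describes all totally disconnected envelopes of $W$, modulo compact normal subgroups.

\begin{thm}\label{lc}
Let $(W,S)$ be admissible, and let $W$ be a lattice in a second countable locally compact group $G$. Then either the conclusion of the first part of Theorem~\ref{main} holds for $G$, or an open subgroup of finite index in $G$ has a compact normal subgroup with quotient $\mathrm{Isom}^+(\mathbb H^n)$ for some $n\ge2$.
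\end{thm}

\section{Half-spaces and walls}

From now on $(W,S)$ is admissible. We refer to \cite{Da} for the Davis complex. It is a $\mathrm{CAT}(0)$ space on which $W$ acts properly and cocompactly, and its walls and half-spaces are convex.

\begin{lem}\label{facts}
The following statements hold.
\begin{enumerate}
\item The stabilizer of a half-space $a$ has finitely many orbits on its wall, and some bounded neighbourhood of the wall is connected. The distance from $w$ to the wall is at most $d(w,r_aw)$.
\item Each half-space has points arbitrarily far from its wall. For each $R$ there is an $R'$ such that any two of its points at distance at least $R'$ from the wall are joined by a path that stays at distance at least $R$ from the wall.
\item For each $k$, all but finitely many of the half-spaces containing $1$ contain at least $k$ half-spaces containing $1$.
\item Every subgroup of finite index in $W$ has trivial centre. In particular $W$ has no nontrivial finite normal subgroup.
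\item The group $W$ contains two rank one isometries of the Davis complex whose axes have no common endpoint.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is standard. For (2), the two deep components in the definition of bipolarity are interchanged by $r_a$. By (1) the remaining components form finitely many orbits under the stabilizer of $a$, so their depth is bounded. Part (3) is the theorem of Brink and Howlett \cite{BH}, in the form given in \cite{Fu}. Part (4) is proved in \cite{Qi}, and (5) in \cite[Section 4]{CF}.
\end{proof}

\begin{lem}\label{three}
For each $K$ there are pairwise disjoint half-spaces $a_1,a_2,a_3$ with the following property. If $L$ is large enough, any path in the Davis complex that joins two of them and avoids the ball of radius $L$ about a fixed base point has length at least $KL$.
\end{lem}

\begin{proof}
Let $\ell,\ell'$ be the axes in Lemma~\ref{facts}(5), and let $\pi$ be the nearest point projection onto $\ell$, which we identify with $\mathbb R$. Rank one axes are contracting \cite{BF}. That is, there is a $B$ such that each ball disjoint from $\ell$ has projection of diameter at most $B$, and such that a geodesic whose endpoints have projections more than $B$ apart passes within $B$ of every point of $\ell$ between these projections.

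Choose a wall that $\ell$ crosses transversally, and let $a$ be the side containing the positive end of $\ell$. The distance from $\ell(s)$ to $a$ is a convex function of $s$, so it tends to infinity as $s\to-\infty$. Since $a$ is convex, $\pi(a)$ is bounded below. Likewise $\pi(-a)$ is bounded above. Translating along $\ell$, we obtain for any $n$ half-spaces with $\pi(a_1)\subseteq(-\infty,-n]$ and $\pi(a_2)\subseteq[n,\infty)$.

The projection of $\ell$ onto $\ell'$ is bounded, as the axes have no common endpoint. So the same construction along $\ell'$ gives a half-space $a_3$ missing the $B$-neighbourhood of $\ell$. Then $\pi(a_3)\subseteq[-C,C]$ for some $C$ independent of $n$.

Take $\ell(0)$ as base point and $n>C$. A path as in the statement has a subpath whose projection lies in $[-n,n]$ and has diameter at least $n-C$. This subpath stays at distance at least $L-n$ from $\ell$, so its length is at least about $(L-n)\bigl((n-C)/B-1\bigr)$. It suffices to take $n$ large in terms of $K$, and $L\ge2n$.
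\end{proof}

\section{Mirrors in an envelope}

Let $G$ be as in Theorem~\ref{main}. If $U$ is a compact open subgroup of measure 1, the covolume of $W$ is the sum of $|W\cap gUg^{-1}|^{-1}$ over the double cosets $WgU$. The finite subgroups of $W$ have bounded order, so $W$ is cocompact. Hence $G$ is compactly generated, and it acts vertex-transitively, with compact open stabilizers, on a connected locally finite graph $X$ (see \cite{KM}). We identify $X$ with its vertex set and fix $o\in X$. The map $w\mapsto wo$ is a quasi-isometry. For $A,B\subseteq X$ we write $A\preccurlyeq B$ if $A$ lies in a bounded neighbourhood of $B$.

Fix a large $R_1$. For a half-space $a$ put $Z_a=\{x\in X\mid d(x,r_ax)<R_1\}$, and let $K_a$ be the set of $x\notin Z_a$ for which some nearest point of $Wo$ lies in $ao$. By Lemma~\ref{facts}(1), if $R_1$ is large enough then
\[
X=K_a\sqcup Z_a\sqcup K_{-a},\qquad wK_a=K_{wa}\quad(w\in W),
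\]
no edge joins $K_a$ to $K_{-a}$, and $Z_a$ is at finite Hausdorff distance from the image of the wall. Parts (1) and (2) of Lemma~\ref{facts} pass to these sets. In particular:

\smallskip\noindent
(P) {\it For each $R$ there is a $C$ such that every vertex of $K_a\cup Z_a$ is within $C$ of a ball of radius $R$ contained in $K_a$.}

\smallskip
Call $A\subseteq X$ \textit{thin\/} if $A\preccurlyeq g_1Z_{a_1}\cup\dots\cup g_nZ_{a_n}$ for some $g_i\in G$ and half-spaces $a_i$. Applying (P) $n$ times, we see that for each $R$ every sufficiently large ball contains a ball of radius $R$ missing $A$. So a finite intersection of sets $gK_a$ is thin if and only if it does not contain arbitrarily large balls. Using (P) again, $gK_a\cap hK_{-b}$ is thin if and only if $gK_a\preccurlyeq hK_b$.

We work in the Boolean algebra of subsets of $X$ modulo thin sets, and write $\le$ for inclusion in this algebra. A \textit{root\/} is the class $\alpha$ of a set $gK_a$, and $\Phi$ is the set of roots. Two such sets give the same root exactly when they are at finite Hausdorff distance. The complement of $\alpha$ is a root $-\alpha$. We call $gr_ag^{-1}$ a \textit{reflection in\/} $\pm\alpha$; there may be many reflections in a given root. Roots $\alpha$ and $\beta$ \textit{cross\/} if none of the four quadrants $\pm\alpha\cap\pm\beta$ is thin.

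\begin{prop}\label{open}
For each half-space $a$ there is a compact open subgroup $U$ of $G$ such that the sets $uK_a$, for $u\in U$, are at uniformly bounded Hausdorff distance from $K_a$. In particular the stabilizer of each root is open.
\end{prop}

\begin{proof}
Write $r=r_a$. Let $D$ be a subset of $K_a$, consisting of all its vertices sufficiently far from $Z_a$, such that any two vertices of $D$ are joined by a path at distance more than $R_1+1$ from the complement of $K_a$. Choose $p\in D$, and let $U$ be the pointwise stabilizer of $\{p,rp\}$. It is normalized by $r$, and $p\in uK_a$ for all $u\in U$.

We claim that $D\subseteq uK_a$ for all $u\in U$. If not, some path as above has consecutive vertices $x,y$ such that $x\in vK_a$ for all $v\in U$, while $y\notin uK_a$ for some $u\in U$. Then $y\in uZ_a$. So $t=uru^{-1}$ moves $x$ by at most $R_1+1$, and therefore $tx\in K_a$. But $t=vr$ for some $v\in U$, and so $x\in tK_a=vK_{-a}$. This contradicts $x\in vK_a$.

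By (P) it follows that $K_a$ lies in a fixed neighbourhood of each $uK_a$. Applying $u^{-1}$ gives the reverse inclusion.
\end{proof}

\begin{lem}\label{distinct}
Distinct half-spaces $a,b$ of $W$ give distinct roots.
\end{lem}

\begin{proof}
Suppose that they give the same root. Then $b\ne-a$, and $a\setminus b$ and $b\setminus a$ lie in a bounded neighbourhood of the wall of $a$. Let $D=\langle r_a,r_b\rangle$. If $D$ is finite then $a\setminus b$ contains a fundamental domain for $D$, and so $X$ is thin, which is false.

So $D$ is infinite. We may assume that $a\subset b$, and then $b\setminus a$ is a fundamental domain for $D$. Only finitely many walls are within a given Hausdorff distance of the wall of $a$. So a subgroup $Z$ of finite index in the stabilizer of $a$ also stabilizes $b$, and it has finitely many orbits on $b\setminus a$. Hence $\langle Z,r_ar_b\rangle$ has finite index in $W$. Its centre contains $r_ar_b$, contrary to Lemma~\ref{facts}(4).
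\end{proof}

\begin{prop}\label{mirrors}
There are $G$-equivariant partitions $X=H_\alpha\sqcup Y_\alpha\sqcup H_{-\alpha}$, for $\alpha\in\Phi$, and a constant $\kappa$, with the following properties.
\begin{enumerate}
\item The set $Y_\alpha=Y_{-\alpha}$ is connected, and no edge joins $H_\alpha$ to $H_{-\alpha}$. If $\alpha$ is the class of $gK_a$, then $H_\alpha$ and $Y_\alpha$ are at uniformly bounded Hausdorff distance from $gK_a$ and $gZ_a$.
\item Each reflection in $\alpha$ moves each vertex of $Y_\alpha$ by at most $\kappa$.
\item Each vertex lies in $Y_\alpha$ for at most $\kappa$ roots $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha$ be the class of $K_a$ and $L$ its stabilizer. As $L$ is open, $L\cap W$ is cocompact in $L$, and by Lemma~\ref{distinct} it stabilizes $a$. So $L$ is a finite union of sets $cU(L\cap W)$, with $U$ as in Proposition~\ref{open}. It follows that $L$ moves $K_a$ by a uniformly bounded Hausdorff distance. Since $r_a$ normalizes $L$, the same holds for $K_{-a}$, and hence for $Z_a$.

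Let $Y_\alpha$ be a neighbourhood of $LZ_a$ so large that it is connected and that the sets $gK_a$, for $g\in L$, all agree outside it. Put $H_{\pm\alpha}=K_{\pm a}\setminus Y_\alpha$. These sets are $L$-invariant, and we transport them by $G$, starting from one $\alpha$ in each orbit. Since $W$ has finitely many orbits of half-spaces, (1) and (2) hold.

The pairs $(x,\alpha)$ with $x\in Y_\alpha$ form finitely many $G$-orbits, by Lemma~\ref{facts}(1). The stabilizer of $x$ is compact and the stabilizer of $\alpha$ is open, so (3) follows.
\end{proof}

We call $Y_\alpha$ the \textit{mirror\/} of $\pm\alpha$, and regard mirrors as distinct when their pairs of roots are distinct. Put $\bar H_\alpha=H_\alpha\cup Y_\alpha$, which is a connected set. Property (P) and Lemma~\ref{facts}(2) hold for $H_\alpha$ and $Y_\alpha$. We shall make repeated use of the following consequence of (3).

\smallskip\noindent
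(F) {\it For fixed $n$ and $R$, the tuples $(x,\alpha_1,\dots,\alpha_n)$ with $d(x,Y_{\alpha_i})\le R$ for all $i$ form finitely many $G$-orbits.}

\begin{lem}\label{nested}
\begin{enumerate}
\item If $Y_\alpha\cap Y_\beta=\emptyset$ then $\bar H_{\pm\beta}\subseteq H_{\pm\alpha}$ for some choice of signs. In particular $\alpha$ and $\beta$ do not cross.
\item There is a $C$ such that $H_\beta$ lies in the $C$-neighbourhood of $H_\alpha$ whenever $\beta\le\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the connected set $Y_\alpha$ lies on one side of $Y_\beta$, say in $H_{-\beta}$. Then $\bar H_\beta$ is connected and misses $Y_\alpha$.

For (2), note that at most one quad-rant is thin when $\beta\ne\pm\alpha$. So if the mirrors are disjoint then $H_\beta\cap H_{-\alpha}=\emptyset$, by (1). The pairs with intersecting mirrors form finitely many orbits, by (F).
\end{proof}

Let $\mathscr A$ be a finite set of mirrors. A \textit{region\/} of $\mathscr A$ is an intersection, not thin, of one root for each mirror in $\mathscr A$. Two regions are \textit{adjacent across\/} $Y\in\mathscr A$ if they differ only in the root chosen for $Y$, and $Y$ has vertices lying arbitrarily deep in all their other roots simultaneously. If a reflection $t$ with mirror $Y$ preserves $\mathscr A$, then $t$ interchanges any two such regions, by Proposition~\ref{mirrors}(2).

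\begin{lem}\label{regions}
The adjacency graph of the regions of $\mathscr A$ is connected.
\end{lem}

\begin{proof}
We use induction on $|\mathscr A|$, the case $|\mathscr A|\le1$ being clear. Suppose that the regions are divided into two nonempty classes with no adjacency between them. For large $R$, every vertex at distance more than $R$ from all the mirrors of $\mathscr A$ lies in a region. These vertices are $C$-dense for some $C$, and the two classes divide them into sets $A$ and $B$. Let $I$ be the set of vertices within $C+1$ of both $A$ and $B$.

We claim that $I\preccurlyeq Y$ for every $Y\in\mathscr A$. Otherwise there are $x_n\in I$ and a proper subset $\mathscr A'$ of $\mathscr A$ such that the mirrors in $\mathscr A'$ stay at bounded distance from $x_n$, while the others recede to infinity with $x_n$ on a fixed side of each. By (F) we may assume that $x_n=g_nx_1$, where $g_n$ fixes all the roots of $\mathscr A'$. Any ball or vertex witnessing a region or an adjacency of $\mathscr A'$ is carried by $g_n$ to one at bounded distance from $x_n$. So adjoining the fixed sides embeds the graph of $\mathscr A'$ in that of $\mathscr A$. The image is connected by induction. For large $n$ it contains the regions of the points of $A$ and $B$ near $x_n$, a contradiction.

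A path avoiding $I$ stays within $C$ of only one of $A$ and $B$. Hence, by Lemma~\ref{facts}(2), each root $\alpha$ of $\mathscr A$ satisfies $\alpha\le A$ or $\alpha\le B$. So the class of $A$ is $\pm\alpha$. This cannot hold for two different mirrors.
\end{proof}

The next result says that any two roots meet at a definite angle, which is acute, right or obtuse.

\begin{prop}\label{angles}
Let $\alpha,\beta\in\Phi$, and let $t$ be a reflection in $\alpha$.
\begin{enumerate}
\item Either $\beta\setminus t\beta\le\alpha$ or $\beta\setminus t\beta\le-\alpha$.
\item If $\alpha$ and $\beta$ cross, every vertex $x$ is within $C\bigl(d(x,Y_\alpha)+d(x,Y_\beta)+1\bigr)$ of each of the four sets $H_{\pm\alpha}\cap H_{\pm\beta}$. Here $C$ does not depend on $\alpha$ and $\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r$ be a reflection in $\beta$, and put $D=\langle r,t\rangle$ and $\rho=tr$. Define $Y_{2k}=\rho^kY_\beta$ and $Y_{2k+1}=\rho^kY_\alpha$. Then $t_k=\rho^kr$ is a reflection with mirror $Y_k$, and $t_jY_k=Y_{2j-k}$.

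Suppose first that $Y_j=Y_k$ for some $j\ne k$. Then all the mirrors $Y_{j+n(k-j)}$ coincide, so every power of $\rho^{k-j}$ moves the vertices of $Y_j$ by at most $2\kappa$. Thus $D$ has bounded orbits, and $\mathscr A=\{Y_k\}$ is finite. By Lemma~\ref{regions}, $D$ is transitive on the regions of $\mathscr A$.

A shortest path between two regions crosses no mirror twice, since we could shorten it by reflecting the part between the crossings. So two regions in $\beta\setminus t\beta$ are joined by a path of regions in $\beta\setminus t\beta$. This path does not cross $Y_\alpha$, because $t$ takes $\beta\setminus t\beta$ to the disjoint set $t\beta\setminus\beta$. This proves (1).

For (2), move $x$ a bounded distance so that it lies in a region. One of finitely many elements of $D$ then takes it into any prescribed region. Each of these moves $x$ by at most a constant multiple of $d(x,rx)+d(x,tx)$, which gives the bound. The constant is uniform since crossing pairs form finitely many orbits, by Lemma~\ref{nested}(1) and (F).

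Now suppose that the $Y_k$ are distinct. For $x\in X$ let $P(x)=\{k\in\Z\mid x\in\rho^kH_\beta\}$. Then
\[
|P(x)\mathbin\triangle P(y)|\le\kappa\bigl(d(x,y)+1\bigr),\qquad P(\rho x)=P(x)+1,
\]
and $P(rx)$ differs finitely from $-(\Z\setminus P(x))$. So $P(x)$ differs finitely from a half-line, and therefore $|P(x)\mathbin\triangle P(\rho^nx)|\ge n$ for all $x$ and $n\ge1$. A vertex of $Y_0\cap Y_n$ is moved at most $2\kappa$ by $\rho^n=t_nt_0$. So $Y_0\cap Y_n=\emptyset$ for large $n$.

Suppose that the roots of $Y_0$ and $Y_{2n}$ do not cross; these are $\pm\beta$ and $\pm t_n\beta$. The quadrants $\beta\setminus t_n\beta$ and $t_n\beta\setminus\beta$ are interchanged by $t_n$, so neither is thin. Hence $\delta\cap t_n\delta$ is thin for $\delta=\beta$ or $\delta=-\beta$. By Proposition~\ref{mirrors}(2), $Y_n$ has no vertices very deep in $H_\delta$. By Lemma~\ref{facts}(2), $\delta$ is contained in a root of $Y_n$. In particular the roots of $Y_0$ and $Y_n$ do not cross.

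Descending from a large power of 2 to $n=1$, we find that $\delta\cap t\delta$ is thin and $\delta\le\pm\alpha$ for one of $\delta=\pm\beta$. Then $\beta\setminus t\beta$ is $\delta$ or $t\delta$, which proves (1). Part (2) is vacuous in this case.
\end{proof}

\begin{lem}\label{sector}
If $\alpha,\alpha'\in\Phi$ and $\alpha\cap\alpha'$ is not thin, there is a root $\delta\le\alpha\cap\alpha'$.
\end{lem}

\begin{proof}
Take $a_1,a_2,a_3$ from Lemma~\ref{three} for a large $K$. Then choose $w\in W$ with $p=wo$ very deep in $H_\alpha\cap H_{\alpha'}$, and let $\delta_i$ be the root of $wa_i$. The distance from $p$ to $Y_{\delta_i}$ is bounded in terms of $K$. It suffices to show that $\delta_i\not\le\alpha$ for at most one $i$, since the same will hold for $\alpha'$. Put $L=d(p,Y_\alpha)$.

By Lemma~\ref{nested}(2) neither of $\pm\delta_i$ is contained in $-\alpha$. So if $\delta_i\not\le\alpha$, then either $\delta_i$ crosses $\alpha$ or $-\alpha\le\delta_i$. In the second case $\delta_j\le\alpha$ for $j\ne i$.

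It remains to exclude that two of the $\delta_i$ cross $\alpha$. In that case Proposition~\ref{angles}(2) gives a vertex of $H_{-\alpha}$ in each of them, within $2CL$ of $p$. Join these vertices by a geodesic. Replace each part of it lying in $H_\alpha$ by its image under a reflection in $\alpha$, and close the gaps by paths of length at most $\kappa+2$. The new path avoids the ball of radius $L-\kappa-3$ about $p$, and its length is at most $C'L$ with $C'$ independent of $K$. For large $K$ this contradicts Lemma~\ref{three}.
\end{proof}

\section{The construction of chambers}

An \textit{orientation\/} is a subset of $\Phi$ containing exactly one of $\alpha$ and $-\alpha$ for each $\alpha$. Fix an orientation $\sigma_o$ containing all $\alpha$ with $o\in H_\alpha$. Let $\mathscr O$ be the set of orientations that differ from $\sigma_o$ in finitely many roots, with the metric $d(\sigma,\tau)=|\sigma\setminus\tau|$. By Proposition~\ref{mirrors}(3), $G$ preserves $\mathscr O$.

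Let $t$ be a reflection in $\alpha$. We call a root $\beta$ \textit{acute\/} for $(\alpha,t)$ if $\beta\ne t\beta$ and $\beta\setminus t\beta\le\alpha$. By Proposition~\ref{angles}, each orbit of size 2 of $\langle t\rangle$ on $\Phi$ has exactly one acute member. The root $\alpha$ is acute, and if $\beta$ is acute then so is $-t\beta$.

\begin{defn}{\rm
The \textit{compression\/} $\sigma^\alpha$ of $\sigma\in\mathscr O$, with respect to $(\alpha,t)$, is obtained by replacing $t\beta$ with $\beta$ whenever $\beta$ is acute, $t\beta\in\sigma$ and $\beta\notin\sigma$. We call $\sigma$ a \textit{chamber\/} if $\sigma^\alpha=\sigma$ for all $\alpha\in\sigma$ and all reflections $t$ in $\alpha$.}
\end{defn}

Note that $\sigma^\alpha$ is an orientation containing $\alpha$. It lies in $\mathscr O$, since only roots of $\sigma\mathbin\triangle t\sigma$ are affected.

\begin{lem}\label{toward}
\begin{enumerate}
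\item If $\tau^\alpha=\tau$ and $\alpha\notin\sigma$, then $d(\sigma^\alpha,\tau)<d(\sigma,\tau)$.
\item For all but finitely many $\alpha\in\sigma_o$ we have $\sigma_o^\alpha=\sigma_o$, for every reflection $t$ in $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\tau$ contains just one root of an orbit $\{\beta,t\beta\}$, it contains the acute one. So compressing $\sigma$ increases the disagreement on no orbit, and it removes the disagreement on $\{\alpha,-\alpha\}$. This proves (1).

For (2) it suffices to show that, for $\beta$ acute, the set $H_\alpha\cap\bar H_{t\beta}\cap\bar H_{-\beta}$ lies within a uniformly bounded distance of $Y_\alpha$. If $Y_\alpha\cap Y_\beta=\emptyset$, then Lemma~\ref{nested}(1) and acuteness give $\bar H_\beta\subseteq H_\alpha$ or $\bar H_{-\beta}\subseteq H_{-\alpha}$, and the set is empty.

The other triples $(\alpha,\beta,t\beta)$ form finitely many orbits by (F), so we may fix one. As $\alpha\cap t\beta\cap-\beta$ is thin, there is an $R$ such that $H_\alpha\cap H_{t\beta}\cap H_{-\beta}$ contains no ball of radius $R$. On the other hand $t\beta\setminus\beta$ is not thin, and each $x\in\bar H_{t\beta}\cap\bar H_{-\beta}$ is within a bounded distance of a ball of radius $R$ in $H_{t\beta}\cap H_{-\beta}$. This follows from (P) if $x$ is far from one of the two mirrors, and from (F) otherwise. So $x$ is not deep in $H_\alpha$.
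\end{proof}

For $\sigma\in\mathscr O$ and $\varepsilon\in\Phi$ let $f_\sigma(\varepsilon)$ be the number of $\beta\in\sigma$ with $\beta\le\varepsilon$.

\begin{lem}\label{finite}
Each $f_\sigma(\varepsilon)$ is finite, and $f_\sigma(\varepsilon)=0$ for all but finitely many $\varepsilon\notin\sigma$. For each $k$, only finitely many $\varepsilon\in\sigma$ have $f_\sigma(\varepsilon)\le k$.
\end{lem}

\begin{proof}
The distance from $o$ to $H_\beta$ is bounded as $\beta$ ranges over $\sigma$. Suppose that $\beta\in\sigma$ and $\beta\le\varepsilon$. By Lemma~\ref{nested}(2), a chosen vertex of $H_{-\varepsilon}$ is near $H_{-\beta}$, so $Y_\beta$ meets a ball depending only on $\sigma$ and $\varepsilon$. By the same lemma $o$ is near $H_\varepsilon$. If also $-\varepsilon\in\sigma$, then $Y_\varepsilon$ meets a ball depending only on $\sigma$. This proves the first two assertions.

Now let $\varepsilon\in\sigma$ be the class of $gK_a$, with $Y_\varepsilon$ far from $o$. Then $g^{-1}o$ is near $wo$ for some $w$ lying deep in $a$. By Lemma~\ref{facts}(3) there are as many half-spaces $b$ as we please with $w\in b\subseteq a$. The classes of the $gK_b$ are distinct by Lemma~\ref{distinct}, and they are contained in $\varepsilon$. All but a bounded number of them lie in $\sigma_o$, and hence all but a bounded number lie in $\sigma$.
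\end{proof}

\begin{prop}\label{exist}
There exists a chamber.
\end{prop}

\begin{proof}
We write $[\,\cdot\,]$ for the truth value of a statement. By Lemma~\ref{finite} we may define
\[
E(\sigma)=\sum_{\varepsilon\in\Phi}\bigl(z^{f_\sigma(\varepsilon)}-[\varepsilon\notin\sigma]\bigr)\in\Z[[z]].
\]
Order $\Z[[z]]$ by calling a series positive if its first nonzero coefficient is positive. For fixed $i+j$, the series $z^i+z^j$ is then a strictly increasing function of $|i-j|$.

We claim that $E(\sigma^\alpha)\ge E(\sigma)$ for every $(\alpha,t)$. We compare the two sums on each orbit of $\langle t\rangle$. Compression does not change the number of members of $\sigma$ in an orbit, nor the value $f_\sigma(\varepsilon)$ when $t\varepsilon=\varepsilon$. So let $\varepsilon$ be acute.

If $\beta$ is acute and $t\beta\le\varepsilon$, then $\beta\le t\varepsilon$, and
\[
\beta\cap\alpha\le t\varepsilon\cap\alpha\le\varepsilon,\qquad \beta\cap-\alpha\le t\beta\le\varepsilon.
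\]
So $\beta\le\varepsilon$. Hence $c(\beta)=[\beta\le\varepsilon]-[t\beta\le\varepsilon]$ is $0$ or $1$. Let $P$ be the sum of $c(\beta)$ over the acute $\beta\in\sigma\setminus t\sigma$, and $Q$ its sum over the acute $\beta\in t\sigma\setminus\sigma$. Compression leaves $f_\sigma(\varepsilon)+f_\sigma(t\varepsilon)$ unchanged, and it changes $f_\sigma(\varepsilon)-f_\sigma(t\varepsilon)$ from $P-Q$ to $P+Q$. The claim follows. Moreover, the inequality is strict if $P$ and $Q$ are both positive for some $\varepsilon$.

By Lemma~\ref{toward}, finitely many compressions take any member of $\mathscr O$ to an orientation that agrees with $\sigma_o$ outside a fixed finite set of roots. There are only finitely many such orientations. So $E$ attains its maximum on $\mathscr O$, say at $\sigma$.

Suppose that $\alpha\in\sigma$ and that some acute $\beta$ lies in $t\sigma\setminus\sigma$. By Lemma~\ref{sector} there is a root $\delta\le t\beta\setminus\beta\le-\alpha$. The root $\varepsilon=-\delta$ contains $\alpha$, so it is acute. For this $\varepsilon$ we have $c(\alpha)=c(\beta)=1$, whence $P,Q>0$. This contradicts maximality. So $\sigma$ is a chamber.
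\end{proof}

Let $\mathscr C$ be the set of chambers. It is $G$-invariant, and we make it a graph by joining chambers at distance 1. If $\sigma$ is a chamber and $-\alpha\in\sigma$, then $\sigma^\alpha=t\sigma$. So Lemma~\ref{toward}(1) gives
\begin{equation}\label{fold}
d(t\sigma,\tau)<d(\sigma,\tau)
\end{equation}
whenever the chambers $\sigma,\tau$ differ on the mirror of $t$. In particular, an edge of $\mathscr C$ that crosses a mirror is inverted by every reflection with that mirror.

\begin{prop}\label{connected}
The graph $\mathscr C$ is connected and locally finite, and its path metric is $d$. The action of $G$ is vertex-transitive, with compact open stabilizers.
\end{prop}

\begin{proof}
Suppose that $\mathscr C$ is disconnected. Choose $\sigma,\tau$ in different components $\mathscr C_0,\mathscr C_1$ with $d(\sigma,\tau)$ minimal, and put $N=\sigma\setminus\tau$. Let $t$ be a reflection in some $\alpha\in N$. By \eqref{fold} and minimality, $t$ interchanges $\mathscr C_0$ and $\mathscr C_1$. So no edge of either component crosses $Y_\alpha$. Thus $N$ is exactly the set of roots belonging to every chamber of $\mathscr C_0$ and to no chamber of $\mathscr C_1$. It follows that $\beta\mapsto-t\beta$ is an involution of $N$, and it fixes $\alpha$.

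Each $\beta\in N$ lies in $\sigma\setminus t\sigma$, so it is acute for $(\alpha,t)$. Hence $\alpha\le\beta\cup-t\beta$. So, outside a thin set, each vertex of $H_\alpha$ lies in more than half of the sets $H_\beta$ with $\beta\in N$. Exchanging $\sigma$ and $\tau$, we find that each vertex of $H_{-\alpha}$ outside a thin set lies in fewer than half of them. Therefore $\alpha\cap-\alpha'$ is thin for all $\alpha,\alpha'\in N$. So $|N|=1$, and $\sigma$ is adjacent to $\tau$, a contradiction.

As every edge is inverted by a reflection, $G$ is vertex-transitive. A shortest path crosses no mirror twice, so the path metric is $d$. The stabilizer of a chamber $\sigma$ contains the intersection of the stabilizers of $o$ and of finitely many roots, so it is open. A bound on $d(\sigma,g\sigma)$ bounds the number of walls of $W$ separating $o$ from $go$, and hence bounds $d(o,go)$. So stabilizers are compact and $\mathscr C$ is locally finite.
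\end{proof}

\begin{lem}\label{polygon}
Let $e,e'$ be distinct edges at a chamber $\sigma$. Suppose that some chamber differs from $\sigma$ on the mirrors of both edges. Then there is a unique such chamber $\sigma^*$ nearest to $\sigma$, and every other such chamber is joined to $\sigma$ by a geodesic through $\sigma^*$. The geodesics from $\sigma$ to $\sigma^*$ form a cycle. This cycle is also the one determined by any two of its consecutive edges, and each reflection that inverts one of its edges preserves it.
\end{lem}

\begin{proof}
Choose any reflections $t,t'$ inverting $e,e'$. Put $\sigma_0=\sigma$, $\sigma_1=t\sigma$ and $\sigma_{k+2}=tt'\sigma_k$, so that $\sigma_{-1}=t'\sigma$. This is a path. Its edge $\{\sigma_k,\sigma_{k+1}\}$ is inverted by a reflection $t_k\in\langle t,t'\rangle$, and $t_k\sigma_j=\sigma_{2k+1-j}$.

If the edges of the path cross distinct mirrors, it is a geodesic line. Otherwise let the edges numbered $i$ and $i+m$ cross the same mirror, with $m\ge2$ minimal. Then $t_i$ inverts both, which gives $\sigma_{i-m}=\sigma_{i+m}$ and $\sigma_{i+1-m}=\sigma_{i+1+m}$. So $(tt')^m$ fixes every $\sigma_k$. The path is then a cycle of length $2m$ in which any $m$ consecutive edges form a geodesic.

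Let $\tau$ be any chamber, and let $\sigma_i$ be nearest to $\tau$. By \eqref{fold}, $\tau$ and $\sigma_i$ agree on all the mirrors crossed by the path. So if $\tau$ differs from $\sigma$ on the mirrors of $e$ and $e'$, the path is a cycle, $\sigma_i=\sigma_m$, and $d(\sigma,\tau)=m+d(\sigma_m,\tau)$. Thus $\sigma^*=\sigma_m$. If instead $\tau$ lies on a geodesic from $\sigma$ to $\sigma^*$, it differs from $\sigma$ only on mirrors of the cycle, and so $\tau=\sigma_i$.

The cycle is therefore independent of the choice of $t$ and $t'$. The last assertions follow by applying the construction at its other vertices.
\end{proof}

We call these cycles \textit{polygons}. We write $2m(e,e')$ for the length of the polygon through $e$ and $e'$, and put $m(e,e')=\infty$ if there is none.

Filling in the polygons makes $\mathscr C$ simply connected. Indeed $\mathscr C$ is bipartite, so it suffices to show that two geodesics with the same endpoints are homotopic. We use induction on their length. If their last edges differ, Lemma~\ref{polygon} and the inductive hypothesis allow us to reroute them along the two halves of a polygon.

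\subsection*{Proof of Theorem \ref{main}}
Fix a chamber $\sigma_0$. Let $S_0$ be the set of edges at $\sigma_0$, and let $W_0$ be the Coxeter group on $S_0$ with matrix $m(e,e')$. A \textit{labelling\/} of a set $F$ of chambers is a map from the edges meeting $F$ to $S_0$ with two properties:
\begin{itemize}
\item[(i)] on the edges at each $\sigma\in F$ it is a bijection preserving $m$;
\item[(ii)] labelled edges of a polygon that are an even distance apart along it have the same label.
\end{itemize}
The set $\{\sigma_0\}$ has an obvious labelling.

Let $t$ be a reflection in a root $\alpha\in\sigma_0$. The associated \textit{fold\/} $\varphi$ fixes the chambers containing $\alpha$ and the edges at these chambers, and acts as $t$ on all other chambers and edges. Since $t$ inverts the edges crossing $Y_\alpha$, the fold agrees with $1$ or $t$ on all the edges at any one chamber. It maps a polygon not crossing $Y_\alpha$ onto a polygon. By Lemma~\ref{polygon} it maps a polygon crossing $Y_\alpha$ into itself, moving each edge an even distance. Hence a labelling of $\varphi(F)$ pulls back to a labelling of $F$. By \eqref{fold}, every finite set is taken to $\{\sigma_0\}$ by finitely many folds. So every finite set has a labelling.

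Let $P$ be the set of chambers that agree with $\sigma_0$ on all the mirrors of reflections of $W$. By Lemma~\ref{distinct}, each of these mirrors belongs to just one reflection of $W$. So the classical argument shows that $P$ is a strict fundamental domain. In detail, the reflections of $W$ that invert an edge leaving $P$ generate a group that is transitive on the classes of chambers cut out by these mirrors. This group contains every reflection of $W$, and so equals $W$. If a nonempty word in these generators stabilizes $P$, the corresponding closed sequence of translates of $P$ crosses some mirror twice, and two letters of the word can be deleted. Thus $W$ acts simply transitively on the translates of $P$.

As $W$ is cocompact in $G$, the set $P$ is finite. Choose a labelling of it. Any finite set $F$ is taken into $P$ by finitely many folds in reflections of $W$. On each $\sigma\in F$ their composite acts as the unique element of $W$ taking $\sigma$ into $P$. The labellings pulled back in this way are therefore compatible, and they define a $W$-invariant labelling of $\mathscr C$.

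By (i) and (ii), following labels defines a right action of $W_0$ on $\mathscr C$. The orbit map $\Cay(W_0,S_0)\to\mathscr C$ is a covering, and every polygon lifts to a closed path. Since filling in the polygons makes $\mathscr C$ simply connected, this map is an isomorphism. The group $W$ preserves labels, so it acts by left multiplication, as a subgroup of index $|P|$ in $W_0$. Its reflections invert edges, so they are reflections of $W_0$. Together with Proposition~\ref{connected}, this proves the first assertion.

Given a second lattice $W'$, define thin sets and roots using the half-spaces of both $W$ and $W'$. Propositions \ref{open} and \ref{mirrors} and Lemmas \ref{distinct} and \ref{finite} use only the lattice from which the root in question comes, and Lemma~\ref{sector} may be proved using $W$. The rest of the construction of $\mathscr C$ uses only the properties of mirrors. So we obtain a single graph $\mathscr C$ and a single Coxeter matrix. The labelling argument, applied to each lattice in turn, embeds both in $W_0$. \qed

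\subsection*{Proof of Theorem \ref{rigid}}
The system $(W,S)$ is admissible by \cite{CP}, so Theorem~\ref{main} applies. Let $K$ be the kernel of the action on $\mathscr C$. We first show that, for each $s\in S_0$, a graph automorphism of $W_0$ fixing $s$ and all $s'$ with $m(s,s')<\infty$ is trivial.

If $W$ is 2-spherical, it fixes a point of every tree on which it acts. So does $W_0$, which contains $W$ with finite index. A label $\infty$ would express $W_0$ as a nontrivial amalgam, so $W_0$ is 2-spherical and the assertion is clear.

If $W$ is a virtual Poincar\'e duality group, then so is $W_0$. By \cite[Theorem 10.9.2]{Da}, $W_0$ is the product of a finite Coxeter group and a Coxeter group whose nerve is a generalized homology sphere. Our automorphism fixes the generators of the finite factor, and it fixes a top-dimensional simplex of this nerve pointwise. The nerve is a gallery-connected pseudomanifold, so the automorphism is trivial.

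Each $g\in G$ induces, at each vertex $w$ of $\Cay(W_0,S_0)$, a permutation $\theta_w$ of the labels preserving $m$. Since $g$ preserves polygons, $\theta_w$ and $\theta_{ws}$ agree on $s$ and on all $s'$ with $m(s,s')<\infty$. So $\theta_w$ is independent of $w$. Thus $G/K$ lies in the semidirect product of $W_0$ with its group of graph automorphisms, and $K$ is open. The conjugates of the reflections of $W$ lie in the normal subgroup $W_0$, and every edge is inverted by one of them. So $G/K$ contains $W_0$, which proves Part a).

Part b) is the case in which $G$ is discrete. For Part c), let $G$ be the automorphism group of the graph. By Lemma~\ref{facts}(4), $W$ is a lattice in $G$. Both $W$ and $\Gamma$ map to $G/K$ with finite kernel and with image of finite index. \qed

\subsection*{Proof of Theorem \ref{lc}}
The group $W$ is acylindrically hyperbolic, by Lemma~\ref{facts}(5) and \cite{Si}. So \cite[Theorem A]{BFS} applies. It says that, after passing to an open subgroup of finite index and factoring out a compact normal subgroup, the embedding of $W$ in $G$ becomes one of the following:
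\begin{itemize}
\item[(1)] an irreducible lattice in a connected centre-free semisimple Lie group without compact factors;
\item[(2)] an $S$-arithmetic lattice involving both finite and infinite places, up to enlarging rank one factors at finite places to groups of tree automorphisms;
\item[(3)] a lattice in a totally disconnected group.
\end{itemize}
In Case (3) the identity component $G^0$ is compact, and we apply Theorem~\ref{main} to $G/G^0$.

A subgroup of finite index in $W$ maps onto $\Z$ \cite{CLR}. By Margulis' normal subgroup theorem, this excludes Case (2) and forces the real rank in Case (1) to be one. The group $G$ then acts isometrically on the associated symmetric space.

If the lattice is not cocompact, this space is real hyperbolic, since the nilpotent subgroups of the $\mathrm{CAT}(0)$ group $W$ are virtually abelian. If it is cocompact, the fixed set of a reflection is a totally geodesic submanifold at finite Hausdorff distance from its wall. Large neighbourhoods of this submanifold separate the space, so it is a hypersurface. Among the symmetric spaces of rank one and non-compact type, only the real hyperbolic spaces have totally geodesic hypersurfaces. \qed

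\end{document}
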